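\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bg}{\mathbf g}

\begin{document}

\title{The failure of Lipschitz regularity for the shear thickening $p$-Stokes system and applications to power law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of the $p$-Laplace system have H\"older continuous gradients, by a theorem of Uhlenbeck. Whether the same is true for the {\it $p$-Stokes system}, which describes slow steady flows of a power law fluid, is a long-standing question in dimensions greater than two.

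We answer it in the negative for strongly shear thickening fluids in high dimensions. There is a fixed dimension in which, for every sufficiently large $p$, the unforced $p$-Stokes system has a solution of locally finite energy with unbounded symmetric gradient. The solution is homogeneous, and it is real analytic away from the origin.

We give two applications, one to the steady Navier--Stokes equations with power law viscosity and one to gradient estimates for the nondegenerate Carreau law.
\end{abstract}

\section{Introduction}

This paper concerns the interior regularity of steady flows of fluids whose viscosity is a power of the shear rate. The mathematical study of such fluids goes back to Ladyzhenskaya \cite{L}, who considered the {\it shear thickening} range $p>2$. The equations resemble the $p$-Laplace system, for which the gradient of every weak solution is locally bounded and H\"older continuous, in all dimensions (\cite{Ur}, \cite{Uh}). We show that the resemblance does not extend to this property.

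Let $\Omega\subset\R^n$ be open, and write $\E u=\frac12(\nabla u+(\nabla u)^T)$ for $u:\Omega\to\R^n$. The $p$-Stokes system is
\begin{equation}\label{PS}
\operatorname{div}\big(|\E u|^{p-2}\E u\big)=\nabla\pi,\qquad \operatorname{div}u=0 .
\end{equation}
By a weak solution we mean a pair $u\in W^{1,p}_{loc}$, $\pi\in L^{p'}_{loc}$ that satisfies \eqref{PS} in the sense of distributions. The field $u$ then minimizes $\int|\E u|^p$ locally among divergence free fields.

We recall what is known. In the plane there is a $C^{1,\alpha}$ theory (\cite{KMS}, \cite{DKS}). In all dimensions $|\E u|^{(p-2)/2}\E u\in W^{1,2}_{loc}$ (\cite{Na}, \cite{KR}). There are also partial regularity results \cite{FS}, and $L^q$ estimates in a restricted range of $q$ \cite{DK}. The proof of the gradient bound in \cite{Uh} uses the fact that $|\nabla u|^p$ is a subsolution of a scalar equation, and that computation does not carry over to \eqref{PS}. The lack of a Lipschitz estimate is the reason why, for instance, the gradient potential estimates of \cite{MZZ} are confined to planar flows.

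In the other direction, general convex functionals have singular minimizers (\cite{Ne}, \cite{SY}, \cite{MS}). In those examples the integrand is built to fit a given map. No such freedom is available in \eqref{PS}. Our main result is the following.

\begin{theorem}\label{main}
There exist an integer $n_0$ and a number $p_0>2$ with the following property. For every $p\ge p_0$ there are $a\in(-1/p,0)$ and a weak solution $(u,\pi)$ of \eqref{PS} in $\R^{n_0}$ such that:
\begin{itemize}
\item[(i)] $u$ and $\pi$ are real analytic away from the origin, and homogeneous of degrees $1+a$ and $(p-1)a$;
\item[(ii)] $|\E u(x)|\ge c|x|^a$ for some $c>0$.
\end{itemize}
Consequently, for all $n\ge n_0$ and all $p\ge p_0$, the system \eqref{PS} has a weak solution in $\R^n$ whose symmetric gradient fails to belong to $L^q_{loc}$ for some finite $q$.
\end{theorem}

The dimension $n_0$ does not depend on $p$. We do not compute $n_0$ or $p_0$, and the theorem leaves the three-dimensional problem open.

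Here is an outline of the construction. We split $\R^n=\R^d\times\R^m$ with $m=d+1$ and seek solutions with the symmetry $O(d)\times O(m)$, a classical device for producing singular minimizers (\cite{BDG}, \cite{M}). Section \ref{two} reduces \eqref{PS} to a system of ordinary differential equations. Our solution is close to a linear flow near one of the two subspaces, and close to the opposite linear flow near the other. Section \ref{three} describes how a solution leaves a linear flow when $p$ is large.

In Section \ref{four} we follow the limiting solutions, which have constant shear rate. For large $n$ they pass through an explicit sinusoidal layer. That layer contains a turning point, which can be crossed only when the layer is in a particular position. This is analogous to the resonance of \cite{AO} and to the canards of \cite{SW}, although we use no results from those papers.

In Section \ref{five} we join the two halves by a degree argument. The exponent $a$ is determined by the matching of the pressure, and the inequality $d<m$ is what makes it negative. Section \ref{six} contains the applications.

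\section{Homogeneous solutions of the $p$-Stokes system}\label{two}

Throughout, $n=d+m$ with $|d-m|=1$ and $d,m\ge4$. Write $x=(x',x'')\in\R^d\times\R^m$, $|x'|=r\cos\theta$ and $|x''|=r\sin\theta$. We set
\[
\e=\frac1{p-2},\qquad B=(p-1)a,\qquad h=(m-1)\cot\theta-(d-1)\tan\theta ,
\]
and consider
\begin{equation}\label{ansatz}
u=r^{1+a}\big(f(\theta)e_r+v(\theta)e_\theta\big),\qquad \pi=r^B\pi_0(\theta).
\end{equation}
The diagonal entries of $r^{-a}\E u$ are
\[
E_r=(1+a)f,\qquad E_\theta=v'+f,\qquad E_1=f-v\tan\theta,\qquad E_2=f+v\cot\theta ,
\]
where $E_1$ and $E_2$ have multiplicities $d-1$ and $m-1$. The only off-diagonal entry is the $r\theta$ entry $s=\frac12(f'+av)$. Incompressibility says that
\[
E_\theta=-E_r-(d-1)E_1-(m-1)E_2,
\]
and from now on we use this expression for $E_\theta$. Then
\[
H=E_r^2+E_\theta^2+(d-1)E_1^2+(m-1)E_2^2+2s^2
\]
is a positive definite quadratic form in $(f,v,s)$, and $|\E u|^2=r^{2a}H$.

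Let $\mu$ be a positive constant multiple of $H^{1/(2\e)}$; the constant can be absorbed into $\pi_0$. Put $g=\mu'/\mu$, so that $H'=2\e Hg$. The radial and angular components of \eqref{PS} are
\[
(\mu s)'+h\mu s+(n+B)\mu E_r=B\pi_0,\qquad (\pi_0-\mu E_\theta)'=\mu L,
\]
where
\[
L=(d-1)\tan\theta\,(E_1-E_\theta)-(m-1)\cot\theta\,(E_2-E_\theta)+(n+B)s .
\]
With $q=B(\pi_0/\mu-E_\theta)$ and $A=q+BE_\theta-hs-(n+B)E_r$ we obtain
\begin{equation}\label{ode}
v'=E_\theta-f,\qquad f'=2s-av,\qquad s'=A-sg,\qquad q'=BL-qg .
\end{equation}

It remains to express $g$ in terms of the unknowns. Let $N$ and $W$ be the first and second total derivatives of $H$ along the vector field obtained by putting $g=0$ in \eqref{ode}. They are functions of $(\theta,f,v,s,q)$. Since $H'=N-4s^2g$, we have
\begin{equation}\label{g}
(4s^2+2\e H)\,g=N,\qquad\text{and hence}\qquad |H'|\le|N| .
\end{equation}
We differentiate this identity, using $N'=W-g(s\,\partial_sN+q\,\partial_qN)$ and $\partial_qN=4s$. This gives
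\begin{equation}\label{gprime}
(4s^2+2\e H)\,g'=W-\frac{(H')^2}{H}-sg\,(\partial_sN+4q+8s').
\end{equation}

The system \eqref{ode}, \eqref{g} makes sense also for $a=B=0$. When $B\ne0$, each of its solutions gives a solution \eqref{ansatz} of \eqref{PS}. It is invariant under multiplication of $(f,v,s,q)$ by a positive constant, and under the reflection
\begin{equation}\label{refl}
(d,m,\theta,f,v,s,q,g)\mapsto\big(m,d,\tfrac\pi2-\theta,f,-v,-s,q,-g\big).
\end{equation}
Where $s\ne0$, the system depends smoothly on $(\e,a,B)$ up to $\e=0$. We call the case $\e=a=B=q=0$ the {\it limiting system}. Along its solutions $H$ is constant, and $\mu$ is defined by $\mu'=g\mu$.

Finally, define $\chi$ and $\eta$ by
\begin{equation}\label{chi}
v=-n\chi\sin\theta\cos\theta,\qquad f=\chi(m\cos^2\theta-d\sin^2\theta)+\eta .
\end{equation}
When $a=B=0$ we have $\eta=\chi'\sin\theta\cos\theta$ and
\[
E_1=m\chi+\eta,\qquad E_2=\eta-d\chi,\qquad E_\theta=\chi(m\sin^2\theta-d\cos^2\theta)-(n-1)\eta .
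\]
It follows that in this case
\begin{align}
H&=(ndm-2n^2\sin^2\theta\cos^2\theta)\chi^2-2n(m\sin^2\theta-d\cos^2\theta)\chi\eta+(n^2-n)\eta^2+2s^2,\label{H}\\
L&=n\big[(n-2)\chi\sin\theta\cos\theta-h\eta+s\big].\label{L}
\end{align}
A constant $\chi$ corresponds to the linear flow $u=\chi\,(mx',-dx'')$.

\section{Solutions near the subspace $x''=0$}\label{three}

In this section $d$ and $m$ are fixed, and constants may depend on them. We construct the solutions that are regular at $\theta=0$ and find their limits as $p\to\infty$.

\subsection{Regular solutions}

Let $\xi=\tan\theta$ and $D=\xi\,\partial_\xi$, and write
\[
u=|x'|^a\big(P(\xi)x',Q(\xi)x''\big),\qquad \pi=|x'|^B\hat\pi(\xi),\qquad DP=\xi^2\lambda,\qquad DQ=-\xi^2\omega .
\]
The matrix $|x'|^{-a}\E u$ has the diagonal entries $e_1=(1+a)P-\xi^2\lambda$ and $e_2=Q-\xi^2\omega$ in the directions of $x'$ and $x''$. Its other diagonal entries are $P$ and $Q$, with multiplicities $d-1$ and $m-1$. Its off-diagonal entry is $\xi T/2$, where $T=\lambda+\xi^2\omega+aQ$. Let $\hat H$ be its squared norm, and put $\hat\mu=(\hat H/\hat H(0))^{1/(2\e)}$ and $\ell=D\hat\mu/\hat\mu$.

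Incompressibility reads $(d+a)P+mQ=\xi^2(\lambda+\omega)$. If this holds at $\xi=0$, it is equivalent to the existence of a function $\vartheta$ with
\begin{equation}\label{lam}
D\lambda=(d+a-2)\lambda-\vartheta,\qquad D\omega=\vartheta-(m+2)\omega .
\end{equation}
We then have
\[
DT=(d+a-2)\lambda-\vartheta+\xi^2\big(\vartheta-(m+a)\omega\big),\qquad
D(e_1-e_2)=\xi^2\big(2\vartheta-(d-1)\lambda-(m-1)\omega\big).
\]
Differentiating $\hat H$ gives
\begin{equation}\label{visc}
\e\hat H\ell=\xi^2\Big[(e_1-e_2)\vartheta+(d-1)(P-e_1)\lambda-(m-1)\xi^2\omega^2+\tfrac12T(T+DT)\Big].
\end{equation}

Put $\Sigma_i=\hat\mu e_i-\hat\pi$ and $M=(m-1)\omega+\frac12(D+\ell+2-d-B)T$. The two momentum equations are
\[
D\Sigma_1=B\Sigma_1+(d-1)\hat\mu(e_1-P)+\tfrac12(D+m)(\hat\mu T),\qquad D\Sigma_2=\xi^2\hat\mu M .
\]
In terms of $j=-2B\Sigma_1/\hat\mu$ they become
\begin{align}
2(D+\ell)(e_1-e_2)+2\xi^2M&=-j+2(d-1)(e_1-P)+(D+\ell+m)T,\label{force}\\
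Dj&=-j\ell-2B\big[(D+\ell)(e_1-e_2)+\xi^2M\big].\label{j}
\end{align}

Equations \eqref{visc} and \eqref{force} are linear in $(\ell,\vartheta)$. Let
\[
w=(\lambda,\omega,j),\qquad \kappa=\xi^2+|w|+|a|+|P+m|+|Q-d| .
\]
For $|B|\le1$ and small $\kappa$, these two equations have the form
\begin{align*}
\e\,(ndm+O(\kappa))\,\ell+\xi^2(n+O(\kappa))\,\vartheta&=\xi^2\,O(\kappa|w|+|a|),\\
(-2n+O(\kappa))\,\ell+(1+O(\kappa))\,\vartheta&=(n-2)\lambda-j+O(\kappa|w|+|a|).
\end{align*}
Set $\e_1=dm\,\e/(2n)$ and $t=\xi^2/\e_1$. Solving, we find, uniformly in $\e$,
\begin{equation}\label{solve}
\vartheta=\frac{(n-2)\lambda-j}{1+t}+O(\kappa|w|+|a|),\qquad |\ell|\le\frac{Ct}{1+t}\,(|w|+|a|).
\end{equation}

Thus $y=(P,Q,\lambda,\omega,j)$ solves a system
\[
t\,\partial_ty=\mathcal Ay+t\,\Phi(t,y).
\]
Here $\Phi$ is analytic in its arguments and in $(\e,a,B)$, including at $\e=0$. The matrix $\mathcal A$ has the eigenvalues $0,0,0,-m/2,-m/2-1$. Given a small number $j_0$, let $y_0\in\ker\mathcal A$ be the vector with
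\[
P=-m,\qquad Q=d+a,\qquad j=j_0 .
\]
The substitution $y=y_0+ty_1$ leads to the equation
\[
y_1(t)=\int_0^1\tau^{-\mathcal A}\,\Phi\big(\tau t,\,y_0+\tau t\,y_1(\tau t)\big)\,d\tau ,
\]
which is solved by contraction in a small complex disc. We call the result the {\it regular solution}. It is analytic in $\xi^2$ and in the parameters. When $B\ne0$, the corresponding $u$ and $\pi$ are therefore analytic across $\{x''=0,\ x'\neq0\}$.

We normalize $\mu(0)=1$. At $\theta=0$ we have $q=-B\Sigma_2=\frac12j_0+B(e_1-e_2)$. Also $(\mu q)'=B\mu L$ by \eqref{ode}. Hence the regular solution satisfies
\begin{equation}\label{I}
\mu q=\tfrac12j_0+B\,I(\theta),\qquad I(\theta)=-n-(m+1)a+\int_0^\theta\mu L\,d\theta .
\end{equation}
This holds for $B=0$ as well, by continuity.

\subsection{The limit $p\to\infty$}

For the limiting system put $X=\xi^2\lambda$ and $Y=\xi^2\omega$. Here $n\chi=P-Q$ and $n\eta=X+Y$. By \eqref{lam} and \eqref{visc},
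\begin{equation}\label{lim}
DX=dX-\Theta,\qquad DY=-mY+\Theta,\qquad nD\chi=X+Y,\qquad \Theta=\mathcal Q/\zeta,
\end{equation}
where
\begin{align*}
\zeta&=\frac s{\sin\theta\cos\theta}=-n\chi+\tfrac12(1+\xi^2)(\lambda-Y),\\
\mathcal Q&=(d-1)\Big(1+\frac1{2\xi^2}\Big)X^2+\frac{d-m}2XY-(m-1)\Big(1+\frac{\xi^2}2\Big)Y^2 .
\end{align*}
For each $c\ge0$, the system \eqref{lim} has exactly one solution with
\begin{equation}\label{tail}
\chi\to-1,\qquad \xi^{-d}X\to c,\qquad Y=O(\xi^d)\qquad\text{as }\xi\to0 .
\end{equation}
Indeed, $D\chi$, $D(\xi^{-d}X)$ and $(D+n)(\xi^{-d}Y)$ are functions of $(\chi,\xi^{-d}X,\xi^{-d}Y)$ whose sizes and Lipschitz constants are $O(\xi^{d-2})$. The contraction principle therefore applies near $\xi=0$. It also gives continuous dependence on $c$, and $\xi^{-d}Y\to0$. We denote this solution by $\mathcal O_c$ and continue it as long as $s>0$.

\begin{theorem}\label{axis}
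Let $\gamma=d/2-1$ and $c_0=\frac12\int_0^\infty t^{m/2-1}(1+t)^{-n/2}dt$. Take $j_0=c\,\e_1^\gamma/c_0$, and let $\e\to0$ with $a=o(\e^\gamma)$. Then the regular solution converges to $\mathcal O_c$ on every interval $[0,\theta_1]$ on which $\mathcal O_c$ is defined. The functions $\mu$ and $I$ converge there as well. The convergence is locally uniform in $c>0$.
\end{theorem}

\begin{proof}
Note that $B\to0$, since $\gamma\ge1$. Put $K=c/c_0$, $\varpi=(\e_1+\xi^2)^\gamma$ and $\Lambda=\lambda/\varpi$. By \eqref{lam} and \eqref{solve},
\begin{equation}\label{Lam}
D\Lambda=\frac{-m\Lambda+j/\varpi}{1+t}+O\Big(\frac{\kappa|w|+|a|}{\varpi}\Big).
\end{equation}
If we drop the error and put $j=j_0$, the bounded solution is
\[
\Lambda_0(t)=\frac K2\Big(\frac{1+t}t\Big)^{m/2}\int_0^t\tau^{m/2-1}(1+\tau)^{-n/2}d\tau .
\]
It tends to $c$ as $t\to\infty$.

Consider first $0\le t\le1$. There $w$ is analytic in $(j_0,a,B,\e)$, and it vanishes when $j_0=a=0$. Since $a=o(j_0)$, linearization gives $w=O(\e^\gamma)$, $j=j_0(1+o(1))$ and $\Lambda=\Lambda_0+o(1)$.

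Next suppose that $|w|\le C_1\varpi$ on an interval $[\sqrt{\e_1},\xi]$, where $\xi\le\xi_0$. On this interval $\kappa=O(\xi^2)$. From \eqref{j} and \eqref{solve} we get
\[
j=j_0\big(1+O(\xi^2)+o(1)\big)+O(|B|\varpi).
\]
Hence the terms dropped from \eqref{Lam} have integral $O(\xi^2)+o(1)$ with respect to $d\xi/\xi$. It follows that
\begin{equation}\label{Lam2}
\Lambda=\Lambda_0+O(\xi^2)+o(1).
\end{equation}
The constants in these errors depend on $C_1$. Together with the second equation in \eqref{lam}, the last two formulas give
\[
|w|\le\big(CK+O(\xi_0^2)+o(1)\big)\varpi ,
\]
with $C$ independent of $C_1$. We choose $C_1>2CK$ and then $\xi_0$ small. By continuity, the bound $|w|\le C_1\varpi$ holds on all of $[0,\xi_0]$ for small $\e$.

We have $j\to0$, and every subsequential limit solves \eqref{lim} on $(0,\xi_0]$. By \eqref{Lam2} it satisfies \eqref{tail}, so it is $\mathcal O_c$. By \eqref{solve}, $|\log\hat\mu|\le C\xi^2+o(1)$, and $L$ is uniformly bounded on $(0,\xi_0]$. Therefore $\mu$ and $I$ converge too. Beyond $\xi_0$ we have $s>0$, and the assertion follows from continuous dependence on parameters.
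\end{proof}

\section{The limiting system in high dimensions}\label{four}

We now follow $\mathcal O_c$ for large $n$, up to the first zero of $s$. In this section constants do not depend on $n$ unless we say so.

\subsection{Departure from the linear flow}

\begin{lemma}\label{depart}
There is an absolute constant $\delta\in(0,1/50]$ such that the following holds for large $n$. Let $\xi_1(c)$ be the first point of $\mathcal O_c$ at which $\lambda=\delta n$. Then $\xi_1$ is continuous where $\xi_1<2$. Every compact subinterval of $(0,2)$ is the image of an interval of values of $c$, with endpoints corresponding to endpoints. If $\xi_1<2$, then on $(0,\xi_1]$ we have
\[
|Y|\le X/10,\qquad \chi=-1+O(1/n),\qquad C^{-1}\le\mu\le C,\qquad I=O(n).
\]
\end{lemma}

\begin{proof}
Suppose that $\xi\le2$, $0<\lambda\le\delta n$, $|Y|\le X$ and $-1\le\chi\le-\frac12$. These conditions hold near $\xi=0$. They imply
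\[
|\zeta+n\chi|\le\tfrac{25}2\lambda,\qquad \zeta\ge n/4,\qquad |\Theta|\le C_2\lambda X .
\]
We choose $\delta$ with $C_2\delta\le1/100$. Then $D\lambda\ge n\lambda/4$, so that $\int\lambda\,d\xi/\xi\le4\delta$. The equation
\[
D(Y/X)=-nY/X+(1+Y/X)\Theta/X
\]
shows that $|Y/X|\le1/10$. The equation for $\chi$ then gives $0\le\chi+1\le C/n$. Thus the conditions persist until $\lambda=\delta n$ or $\xi=2$.

The level $\lambda=\delta n$ is crossed transversally. Moreover $\lambda$ is comparable to $c\,\xi^{d-2}$, because $\int|\Theta/X|\,d\xi/\xi\le C$. This proves the statements about $\xi_1$.

By \eqref{ode} and \eqref{chi},
\[
D\log(\mu\zeta)=-\frac{(m\cos^2\theta-d\sin^2\theta)(\zeta+n\chi)+n\eta}{\zeta}=O(\lambda),
\]
which bounds $\mu$ above and below. Finally, \eqref{L} gives $|L|\,d\theta\le Cn\,d\theta+Cn\lambda\,d\xi/\xi$. Hence $I=O(n)$.
\end{proof}

\subsection{The transition layer}

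We introduce the variables
\[
z=\sqrt{2n}\,\big(\theta-\tfrac\pi4\big),\qquad V=\chi,\qquad U=\sqrt{2/n}\,\eta,\qquad S=-2s/n .
\]
From here on a prime denotes $d/dz$. Put $\bH=2H/n^3$, and let $\bN$, $\bW$ be its first two $z$-derivatives along the field with $g=0$. Put $\bg=\mu'/\mu$, and write the third equation of \eqref{ode} as
\begin{equation}\label{S}
S'=\bA-S\bg .
\end{equation}
Equations \eqref{g} and \eqref{gprime} become
\begin{align}
2\big(S^2/n+\e\bH\big)\,\bg&=\bN,\label{g2}\\
2\big(S^2/n+\e\bH\big)\,\bg'&=\bW-(\bH')^2/\bH-S\bg\,\big(\partial_S\bN+4S'/n+O_n(q)\big).\label{g3}
\end{align}

Let $a=B=q=0$, and set
\[
Z=\sqrt{2/n}\,(d\sin^2\theta-m\cos^2\theta),\qquad S_0=\tfrac32V+ZU .
\]
For bounded $z$ we have $Z=z+O(n^{-1/2})$ and $Z'=1+O(1/n)$. Also $f=\sqrt{n/2}\,(U-ZV)$. From \eqref{ode}, \eqref{chi}, \eqref{H} and \eqref{L} we obtain
\begin{equation}\label{exp}
\begin{aligned}
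V'&=U+O(1/n), & U'&=V+ZU-S+O(1/n),\\
\bH&=\tfrac12V^2+U^2+O(1/n), & \bA&=zS-zV+U+O(n^{-1/2}),\\
\bN&=2U(S_0-S)+O(1/n),\qquad & n^{-2}L&=\tfrac12V+zU-\tfrac12S+O(n^{-1/2}).
\end{aligned}
\end{equation}
These expansions hold, with derivatives, on bounded sets of $(z,V,U,S)$. One more differentiation shows that, at $n=\infty$,
\begin{equation}\label{W}
\bW=\tfrac23\,U^2\,(z_*^2-z^2)\quad\text{where }S=S_0=0,\qquad z_*=3/\sqrt2 .
\end{equation}

The profiles that will appear in the limit are
\[
V_b(z)=\sin\frac{z-b}{\sqrt2},\qquad S_b=\tfrac32V_b+zV_b',\qquad |z-b|\le\frac\pi{\sqrt2}.
\]
Let $b_*=(3+\pi/2)/\sqrt2$. For $b=b_*$ write $z=(3+2\psi)/\sqrt2$, where $-\pi/4\le\psi\le3\pi/4$. Then
\begin{equation}\label{psi}
V_{b_*}=\frac{\sin\psi-\cos\psi}{\sqrt2},\qquad V_{b_*}'=\frac{\sin\psi+\cos\psi}2,\qquad
S_{b_*}=\frac{3\sin\psi+\psi(\sin\psi+\cos\psi)}{\sqrt2}.
\end{equation}
Thus $S_{b_*}$ has the sign of $z-z_*$. Moreover $V_{-b}(z)=-V_b(-z)$ and $S_{-b}(z)=-S_b(-z)$. At $(b,z)=\pm(b_*,z_*)$ we have $\partial_zS_b=2$ and $\partial_bS_b=-3/2$. Hence, for $b$ near $\pm b_*$, the function $S_b$ is negative up to a simple zero $z(b)$, and
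\[
z(\pm b_*)=\pm z_*,\qquad \frac{dz}{db}(\pm b_*)=\frac34 .
\]

Define $\mu_b$ and $J(b)$ by $\mu_b(b-\pi/\sqrt2)=1$ and
\begin{equation}\label{mub}
\frac{\mu_b'}{\mu_b}=z-R_b,\qquad R_b=\frac{zV_b+3V_b'}{2S_b},\qquad
J(b)=\int_{b-\pi/\sqrt2}^{z(b)}\mu_b\Big(\frac{zV_b'}2-\frac{V_b}4\Big)dz .
\end{equation}
The equation for $\mu_b$ is \eqref{S} at $n=\infty$, evaluated on the profile.

\begin{lemma}\label{layer}
Let $z_1$ be the point corresponding to $\xi_1(c)$. Suppose that $n\to\infty$ and $z_1\to b-\pi/\sqrt2$, with $b$ near $\pm b_*$. Fix $z_2\in(b-\pi/\sqrt2,z(b))$. Then $\mathcal O_c$ exists up to $z_2$ for large $n$, and $(V,U)\to(V_b,V_b')$ uniformly on $[z_1,z_2]$. On this interval $-S$ and $\mu$ lie between positive constants. Locally uniformly on $(b-\pi/\sqrt2,z_2]$ we have $S\to S_b$ and, along a subsequence, $\mu\to c_1\mu_b$ with $c_1>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{depart}, at $z_1$ we have
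\[
V=-1+O(1/n),\qquad \delta n^{-1/2}\le U\le Cn^{-1/2},\qquad S=-1-\delta(1-Y/X)+o(1).
\]
So $e=S-S_0$ satisfies $0\le e(z_1)\le\frac12-\frac23\delta$.

Suppose that $V,U$ are bounded, $U\ge\delta n^{-1/2}$, and $-S$ lies between fixed positive constants. By \eqref{S}, \eqref{g2} and \eqref{exp},
\[
e'=\frac{nU}{S}\,e+O(1),\qquad V'=U+O(1/n),\qquad U'=-\tfrac12V-e+O(1/n).
\]
The first equation gives, for some $c_2>0$,
\[
-Cn^{-1/2}\le e\le e(z_1)\exp\big(-c_2\sqrt n\,(z-z_1)\big)+Cn^{-1/2}.
\]
Hence $\int|e|\,dz\to0$. So $V$ converges, together with $U$, to the solution of $V''=-V/2$ with initial data $(-1,0)$. This solution is $V_b$.

These estimates also show that the assumed bounds persist up to $z_2$. Indeed, $U'>0$ while $V\le-1+\delta/2$, and afterwards $U$ is close to $V_b'$, which is bounded below. Further, $S=S_0+e$, where $S_0$ is close to $-3/2$ at all points at which $e$ is not small.

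Finally, $(\log(\mu|S|))'=\bA/S$ is bounded and converges pointwise. This gives the statements about $\mu$.
\end{proof}

\subsection{The turning point}

Put $\rho=1/10$, and let $P_\pm$ be the points $(z,V,U,S)=(\pm z_*,\mp1/\sqrt2,1/2,0)$. At these points and for $n=\infty$,
\[
\bH=\tfrac12,\qquad \bA=2,\qquad \bN=\bW=0,\qquad \partial_S\bN=-1 .
\]
We fix balls $\mathcal U_\pm$ about $P_\pm$, of a small radius $r_0$, on which
\begin{equation}\label{ball}
|\bA-2|\le\rho/4,\qquad |\bW|+\bN^2/\bH\le\rho/4,\qquad |\partial_S\bN+1|\le1/4 .
\end{equation}
This is to hold for all large $n$, provided $|a|+|B|+|q|$ is small depending on $n$.

When $S=0$, the quotient $\bN/\bH$ does not involve $q$. It is a function of $z$ and $\nu=V/U$ which is $C^1$ close to $(3\nu+2z)/(1+\nu^2/2)$. The numerator vanishes at $P_\pm$. So we may also assume that
\begin{equation}\label{mono}
\text{on }\mathcal U_\pm\cap\{S=0\},\ \text{the values of $z$ and $\bN/\bH$ determine $V/U$.}
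\end{equation}

We say that a solution is {\it captured} if at some point it lies in the open ball of radius $r_0/20$ about $P_+$ or $P_-$, with $S<0$ and $|S\bg|<\rho$. The next lemma applies to every $\e\ge0$.

\begin{lemma}\label{trap}
Let $n$ be large. As long as $|a|+|B|+|q|$ remains small, a captured solution stays in $\mathcal U_\pm$ and satisfies
\begin{equation}\label{barrier}
|S\bg|<\rho,\qquad 1\le S'\le3
\end{equation}
until $S$ vanishes.
\end{lemma}

\begin{proof}
While the solution is in $\mathcal U_\pm$ and $|S\bg|\le\rho$, we have $1\le S'\le3$ by \eqref{S}. Thus $|S|$ decreases, and the last bracket in \eqref{g3} is at most $-1/2$. Recall that $|\bH'|\le|\bN|$. Since $S<0$, \eqref{g3} and \eqref{ball} give
\begin{equation}\label{gabs}
2\big(S^2/n+\e\bH\big)\,|\bg|'\le\rho/4-|S\bg|/2 .
\end{equation}
So $|S\bg|$ cannot reach $\rho$. The function $S$ vanishes after a time at most $r_0/20$, and the point $(z,V,U,S)$ moves with speed at most $5$. Hence it does not leave $\mathcal U_\pm$.
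\end{proof}

We call the point at which $S$ vanishes the {\it endpoint} of the solution, and denote its position by $z_e$. By \eqref{barrier} we have $|\bg|\le\rho/(z_e-z)$. Therefore
\begin{equation}\label{dom}
C^{-1}(z_e-z)^\rho\le\mu\le C(z_e-z)^{-\rho},
\end{equation}
where $C$ depends on the values of $\mu$ and $S$ at the point of capture. If $\e=0$, then \eqref{g2} and \eqref{barrier} show that $\bN=0$ at the endpoint.

\begin{theorem}\label{orbits}
There is $\sigma>0$ such that, for all large $n$, there are compact intervals $\mathcal I_\pm\subset(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] For $c\in\mathcal I_\pm$ the solution $\mathcal O_c$ is captured near $P_\pm$. The function $z_e(c)$ maps $\mathcal I_\pm$ continuously onto $[\pm z_*-\sigma,\pm z_*+\sigma]$, and takes endpoints to endpoints.
\item[(ii)] If $\big||z_e|-z_*\big|\ge\sigma/2$, then the value of $\bW$ at the endpoint is nonzero and has the sign of $z_*-|z_e|$.
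\item[(iii)] The value of $I$ at the endpoint is continuous in $c$. It is positive on $\mathcal I_+$ and negative on $\mathcal I_-$.
\end{itemize}
\end{theorem}

\begin{proof}
We first determine the signs of $J(\pm b_*)$. In the integral $J(b_*)$ we have $z>0$, $V_{b_*}<0$ and $V_{b_*}'\ge0$. Hence $J(b_*)>0$.

By reflection, $J(-b_*)$ is a negative multiple of
\[
J_1=\int_{z_*}^{b_*+\pi/\sqrt2}\mu\,(zV'+V'')\,dz .
\]
Here $V=V_{b_*}$, and $\mu$ solves $\mu'/\mu=z-R_{b_*}$ with $\mu(z_*)=1$. Integration by parts gives
\[
J_1=\int_{z_*}^{b_*+\pi/\sqrt2}\mu R_{b_*}V'\,dz-\frac12 .
\]
On $0<\psi\le3\pi/4$ we have $-\psi\le\psi\cot\psi\le1$. So \eqref{psi} yields
\[
\frac1{2\sqrt2}\le R_{b_*}=\frac{3+\psi-\psi\cot\psi}{\sqrt2\,(3+\psi+\psi\cot\psi)}\le\frac z3 .
\]
In particular $\mu$ is increasing, and
\[
J_1\ge\frac1{2\sqrt2}\Big(1+\frac1{\sqrt2}\Big)-\frac12=\frac{\sqrt2-1}4>0 .
\]
Thus $J(-b_*)<0$.

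Choose $\tau>0$ small, and then $\beta>0$ small, so that the following holds for $|b\mp b_*|\le\beta$. On $[z(b)-2\tau,z(b)]$ the curve $(z,V_b,V_b',S_b)$ is within $r_0/40$ of $P_\pm$, and $|S_b'-2|\le\rho/4$. Then $\mu_b$ satisfies \eqref{dom}, so $J$ is continuous. After decreasing $\beta$ we have $\pm J(b)>0$ for all these $b$.

By Lemma \ref{depart}, there is an interval of values of $c$ on which $z_1+\pi/\sqrt2$ runs through $[\pm b_*-\beta,\pm b_*+\beta]$. Consider any sequence $n\to\infty$, with $c$ in this interval and $z_1+\pi/\sqrt2\to b$. By Lemma \ref{layer} and the mean value theorem, $|S'-2|\le\rho/2$ at some point of $[z(b)-2\tau,z(b)-\tau]$. At that point $|S\bg|=|\bA-S'|<\rho$. Hence $\mathcal O_c$ is captured.

After capture, the distance from any point of the solution to its endpoint is at most $5|S|$. We apply Lemma \ref{layer} with $z_2$ arbitrarily close to $z(b)$, and conclude that the endpoint converges to the point of the profile at $z(b)$. By Lemma \ref{depart}, \eqref{exp} and \eqref{dom}, along a subsequence,
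\[
n^{-3/2}I(z_e)=O(n^{-1/2})+\frac1{\sqrt2}\int_{z_1}^{z_e}\mu\Big(\frac V2+zU-\frac S2\Big)dz\ \longrightarrow\ \frac{c_1}{\sqrt2}\,J(b).
\]
This gives the signs in (iii) for large $n$.

For fixed $n$, capture is an open condition. So \eqref{barrier} and \eqref{dom} show that the endpoint and $I(z_e)$ are continuous in $c$. Choose $\sigma$ so that the range of $z(b)$ contains $[\pm z_*-2\sigma,\pm z_*+2\sigma]$. We obtain (i) by passing to a subinterval of values of $c$. Part (ii) follows from \eqref{W} and the convergence of the endpoints.
\end{proof}

\section{Matching and the proof of the main theorem}\label{five}

We now fix $d$ and $m=d+1$ so large that Theorem \ref{orbits} holds for both of the pairs $(d,m)$ and $(m,d)$. We set $n_0=n=2d+1$. Constants may again depend on $n$.

\subsection{The turning point for finite $p$}

\begin{lemma}\label{finite}
Fix $C_*$ and either of the two pairs. Consider the regular solutions of Theorem \ref{axis} with $c\in\mathcal I_\pm$ and $|B|\le C_*\e^{(n-5)/4}$. For small $\e$ they are captured, and their endpoints depend continuously on $(c,B)$. As $\e\to0$, the following statements hold uniformly in $(c,B)$.
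\begin{itemize}
\item[(i)] The endpoint and the value of $I$ there converge to those of $\mathcal O_c$.
\item[(ii)] At the endpoint, $C^{-1}\e^{\rho/2}\le\mu\le C\e^{-\rho/2}$.
\item[(iii)] If $\big||z_e|-z_*\big|\ge3\sigma/4$, then $\bg(z_e)$ is nonzero and has the sign of $z_*-|z_e|$.
\end{itemize}
\end{lemma}

\begin{proof}
The exponent $\gamma$ of Theorem \ref{axis} is $(n-5)/4$ for the first pair and $(n-3)/4$ for the second. Since $|a|\le\e|B|\le C_*\e^{(n-1)/4}$, that theorem applies in both cases. So the solutions are captured for small $\e$.

Suppose that $q$ remains small, so that \eqref{barrier} holds. While $|S|\ge\sqrt\e$, integration of $|\bg|\le\rho S'/|S|$ gives
\[
C^{-1}|S|^\rho\le\mu\le C|S|^{-\rho}.
\]
The remaining interval has length at most $\sqrt\e$. At its beginning $|\bg|\le\rho/\sqrt\e$, and on it $|\bg|'\le C/\e$ by \eqref{gabs}. Hence $\log\mu$ changes there by a bounded amount.

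It follows that $I$ is bounded and that the bounds in (ii) hold all along the solution. By \eqref{I}, $|q|\le C\e^{(n-5)/4-\rho/2}$. Thus $q$ does remain small, and (ii) is proved. The zero of $S$ is transversal, which gives the continuity. Part (i) follows from Theorem \ref{axis}, \eqref{barrier} and \eqref{dom}.

For (iii), suppose that $|z_e|\le z_*-3\sigma/4$; the other case is the same with the signs reversed. At the limiting endpoint we have $\bW>0$ and $\bN=0$. Hence there are $\tau,c_3>0$, independent of $\e$, such that
\[
\bW-(\bH')^2/\bH\ge c_3\quad\text{on }[z_e-\tau,z_e].
\]
On this interval \eqref{g3} shows that $\bg'\ge c_3/(2S^2/n+2\e\bH)$ wherever $\bg\le0$.

Assume that $\bg(z_e)\le0$. Then $\bg$ is nonpositive and increasing on the whole interval. On $[z_e-\sqrt\e,z_e]$ we have $\bg'\ge1/(C\e)$, and therefore $\bg(z_e-\tau)\le-1/(C\sqrt\e)$. For small $\e$ this contradicts the bound $|\bg(z_e-\tau)|\le\rho/\tau$.
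\end{proof}

\subsection{The degree argument}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma=d/2-1=(n-5)/4$. Let $\mathcal I$ be the interval $\mathcal I_+$ for the pair $(d,m)$, and let $\tilde{\mathcal I}$ be the interval $\mathcal I_-$ for the pair $(m,d)$. Consider the box
\[
\mathcal R=\{(c,\tilde c,B):\ c\in\mathcal I,\ \tilde c\in\tilde{\mathcal I},\ -C_*\e^\gamma\le B\le0\}.
\]
Each point of $\mathcal R$ gives two regular solutions with the same $p$ and $a$. We mark the second one with a tilde. After the reflection \eqref{refl}, it solves the same system as the first, and it is regular at $\theta=\pi/2$. In the variables of Section \ref{four} this reflection is
\[
(z,V,U,S,\bg)\mapsto(-z,-V,U,-S,-\bg).
\]
It maps $\mathcal U_-$ onto $\mathcal U_+$.

Evaluating all quantities at the endpoints, we define
\[
\Phi_1=z_e+\tilde z_e,\qquad \Phi_2=\bg+\tilde\bg,\qquad \Phi_3=\frac qf-\frac{\tilde q}{\tilde f}.
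\]
Here $f,\tilde f>0$, because $U-zV=2$ at $P_\pm$. We claim that $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ vanishes in the interior of $\mathcal R$, if $C_*$ is large and $\e$ is small.

{\it The face $B=0$.} Here $\mu q=j_0/2$ is comparable to $\e^\gamma$, while $\tilde\mu\tilde q=\tilde j_0/2$ is comparable to $\e^{\gamma+1/2}$. By Lemma \ref{finite}(ii),
\[
q\ge C^{-1}\e^{\gamma+\rho/2},\qquad \tilde q\le C\e^{\gamma+1/2-\rho/2}.
\]
Since $\rho<1/2$, we have $\Phi_3>0$ on this face.

{\it The face $B=-C_*\e^\gamma$.} By Theorem \ref{orbits}(iii) and Lemma \ref{finite}(i), for small $\e$ we have $I\ge c_4>0$ and $\tilde I<0$. The constant $c_4$ does not depend on $C_*$. We fix $C_*$ so that $C_*c_4\e^\gamma>j_0/2$ for all $c\in\mathcal I$. Then \eqref{I} gives $q<0<\tilde q$. So $\Phi_3<0$ on this face.

{\it The other four faces.} Suppose that $c$ or $\tilde c$ is an endpoint of its interval, and that $\Phi_1=0$. Then $|z_e|=|\tilde z_e|$. By Theorem \ref{orbits}(i) and Lemma \ref{finite}(i), this number differs from $z_*$ by at least $3\sigma/4$. By Lemma \ref{finite}(iii), $\Phi_2$ is nonzero and has the sign of
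\[
\Psi=(z_*-z_e)+(z_*+\tilde z_e).
\]

It follows that the linear homotopy from $\Phi$ to $(\Phi_1,\Psi,\Phi_3)$ has no zeros on $\partial\mathcal R$. The latter map is an invertible linear image of $(z_e-z_*,\tilde z_e+z_*,\Phi_3)$. Each component of this last map has opposite signs on the corresponding pair of opposite faces. Its Brouwer degree is therefore $\pm1$, and the claim follows.

Take a zero of $\Phi$; note that $B<0$ there. Since $\Phi_1=0$, the first solution and the reflected second solution end at the same angle, where both have $s=0$. Since $\Phi_2=0$, they have the same value of $\bN/\bH=2\e\bg$. By \eqref{mono}, their vectors $(f,v)$ are positive multiples of one another. Since $\Phi_3=0$, the same is true of their vectors $(f,v,s,q)$.

We multiply the second solution by a positive constant so that these vectors agree. For $\e>0$ the system \eqref{ode}, \eqref{g} is analytic wherever $H>0$. So the two pieces form a single analytic solution on $(0,\pi/2)$. It is regular at both ends, and $H>0$ on $[0,\pi/2]$. As $B\ne0$, it defines a solution \eqref{ansatz} of \eqref{PS} in $\R^n\setminus\{0\}$ which satisfies (i) and (ii). For large $p$ we have $a=B/(p-1)\in(-1/p,0)$.

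By homogeneity, $u\in W^{1,p}_{loc}(\R^n)$ and $\pi\in L^{p'}_{loc}(\R^n)$. The stress is $O(|x|^B)$ with $B>-1$. Cutting off a test function in a ball of radius $r$ about the origin therefore produces an error $O(r^{n-1+B})$, which tends to zero with $r$. Hence $(u,\pi)$ is a weak solution in $\R^n$.

Finally, $\E u\notin L^q_{loc}$ for $q\ge n_0/|a|$. In a dimension larger than $n_0$ we take the field $(u,0)$, independent of the additional variables.
\end{proof}

\section{Applications to power law fluids}\label{six}

We first include the convective term.

\begin{corollary}
Let $n\ge n_0$ and $p\ge p_0$. There is a locally H\"older continuous force $F$ for which the system
\[
(u\cdot\nabla)u-\operatorname{div}\big(|\E u|^{p-2}\E u\big)+\nabla\pi=F,\qquad\operatorname{div}u=0
\]
has a weak solution in $W^{1,p}_{loc}(\R^n)$ with $\E u\notin L^\infty_{loc}$.
\end{corollary}

\begin{proof}
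Take the solution of Theorem \ref{main} and put $F=(u\cdot\nabla)u$. In $\R^{n_0}$ this field is smooth away from the origin and homogeneous of degree $1+2a\in(0,1)$. So it is H\"older continuous.
\end{proof}

Our solution has a large shear rate near its singularity. For this reason, removing the degeneracy of the viscosity at $\E u=0$ does not restore the usual gradient bound.

\begin{corollary}
Let $n\ge n_0$ and $p\ge p_0$, and let $\mathbb B_r$ denote the ball of radius $r$ about the origin. There is no constant $C$ such that
\[
\|\E w\|_{L^\infty(\mathbb B_{1/2})}\le C\big(1+\|w\|_{W^{1,p}(\mathbb B_1)}\big)
\]
for all weak solutions $w$ in $\mathbb B_1$ of the Carreau system
\[
\operatorname{div}\big((1+|\E w|^2)^{(p-2)/2}\E w\big)=\nabla\pi,\qquad\operatorname{div}w=0 .
\]
\end{corollary}

\begin{proof}
Let $u$ be the solution of Theorem \ref{main}. For $0<t<1$, let $u_t$ minimize
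\[
\int_{\mathbb B_1}(t^2+|\E w|^2)^{p/2}\,dx
\]
among the divergence free fields $w\in u+W^{1,p}_0(\mathbb B_1)$. By Korn's inequality, the fields $u_t$ are bounded in $W^{1,p}(\mathbb B_1)$. Every weak limit as $t\to0$ minimizes $\int|\E w|^p$ in the same class. By strict convexity it is equal to $u$.

The field $u_t/t$ solves the Carreau system. If the estimate were true, $\E u_t$ would be bounded in $L^\infty(\mathbb B_{1/2})$ uniformly in $t$. Then $\E u$ would be bounded there, contrary to Theorem \ref{main}.
\end{proof}

\end{document}
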